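# Rice Theorems for Logics and Circuits on Finite Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the membership problem for classes of regular languages of finite trees. We prove that it is undecidable for every class lying between first-order logic and its extension with chain quantifiers, modulo counting and any finite set of regular Lindström quantifiers. This refutes the conjecture of Bojańczyk and Michalewski that chain logic is decidable. We also prove that no algorithm tells first-order definable languages from languages that are $\mathrm{NC}^1$-hard under quasipolynomial projections. Hence membership in $\mathrm{AC}^0$ is undecidable. So is membership of a visibly pushdown language in $\mathrm{TC}^0$, unless $\mathrm{NC}^1$ has constant-depth threshold circuits of quasipolynomial size. The proofs first treat separation and then transfer the result to membership.

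## 1. Introduction

On finite words, the expressive power of a formalism can usually be measured by an algorithm. One can decide whether a regular language is definable in first-order logic (FO) [22, 19], in FO with modulo counting [24], or by constant-depth circuits [2]. This problem is called *membership*. Place and Zeitoun [20] solved it for several levels of the quantifier alternation hierarchy by way of a harder problem, *separation*. They also remarked that no natural class with undecidable membership had yet been found.

**Trees.** The same programme has been pursued on finite trees since the work of Thomas [25], with far less success. When FO resists, a natural reaction is to move to a larger and more robust class. One may add modulo counting, quantify over chains, or pass to circuits. For chain logic, Bojańczyk and Michalewski [7] conjectured that membership is decidable. We show that none of these moves helps.

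**Contributions.** We prove two results in the style of Rice's theorem. Each applies to all classes in a wide interval, whether or not they have any closure property.

1. *Logics.* Extend FO with chain quantifiers, all modulo counting quantifiers, and any finite set of regular Lindström quantifiers. Every class between FO and this extension has undecidable membership. This covers chain logic, FO with modulo counting, PDL, CTL\* and FO itself.
2. *Circuits.* Every class that contains FO, and no language that is $\mathrm{NC}^1$-hard under quasipolynomial projections, has undecidable membership. This covers $\mathrm{AC}^0$ and $\mathrm{AC}^0[p]$ for $p$ prime. Under a complexity assumption, it also covers $\mathrm{TC}^0$ for visibly pushdown languages.

Both results come from one construction. Our trees are Boolean formulas satisfying a hidden promise. Along each branch, the values of some gates are pushed on a stack, of which the automaton remembers only a checksum. Certain parts of the tree claim to spell out this stack. A false claim reveals the value of a gate above it, which makes further evaluation useless. True claims spell out a run of a Turing machine whose space is the height of the stack. If the machine rejects, this height is bounded, and FO can evaluate the formula. If it accepts, arbitrary formulas can be embedded.

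This yields a statement about separation. Following the strategy of [20], we then turn it into a statement about membership. Our method relies on branching and says nothing about the alternation hierarchy on words.

**Organization.** Section 2 gives the definitions and Section 3 reviews earlier work. Sections 4 and 5 present the tools and the construction. Section 6 states the main theorems and passes from separation to membership. Sections 7 and 8 treat the rejecting and the accepting case.

## 2. Logics and Circuits on Trees

Trees are finite, ordered, and labeled over a finite ranked alphabet. A *context* is a tree with one hole. We write $C[t]$ for filling the hole, and $CC'$ and $C^n$ for composition. The truth value of a statement $P$ is $[P]\in\{0,1\}$.

### 2.1. Logics

FO uses the ancestor order, the labels, and unary predicates "is an $i$-th child". It can define the prefix order on nodes. *Chain logic* may also quantify over sets of nodes that are linearly ordered by the ancestor relation.

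Let $H$ be a regular language of finite ordered unranked forests over an alphabet $\Delta$. Let $(\theta_a(x))_{a\in\Delta}$ be formulas, possibly with other free variables. Select the nodes satisfying some $\theta_a$, label each with the first such $a$, and keep the ancestor and prefix orders. The formula $Hx.(\theta_a)_a$ states that the resulting forest belongs to $H$. The quantifier $\exists$ and the modulo counting quantifiers are special cases.

For a family $\mathcal Q$ of such languages, $\mathrm{CL}[\mathcal Q]$ is chain logic extended with their quantifiers. Its formulas translate into monadic second-order logic, so they define regular languages.

We say that $H$ has *index at most $N$* if there is a *period* $P\ge1$ such that
$$CX^N[f]\in H\iff CX^{N+P}[f]\in H$$
for all forest contexts $C,X$ and all forests $f$. A family has index at most $N$ if all its members do. Every regular $H$ has finite index. The quantifier $\exists$ has index 1, and modulo counting quantifiers have index 0. Hence any finite family, together with all modulo counting quantifiers, has bounded index.

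### 2.2. Circuits

Circuit classes are nonuniform. A tree is presented to a circuit through the truth tables of its predicates, with nodes listed in prefix order. Thus $\mathrm{FO}\subseteq\mathrm{AC}^0$.

A tree may also be written as a well-bracketed word, its *linearization*. The linearization of a regular tree language is, effectively, a visibly pushdown language.

A *template* $\tau$ is a tree in which some leaves carry Boolean variables. An assignment $a$ yields a tree $\tau(a)$, in which these leaves are labeled 0 or 1. We call a language $L$ *hard* if there is a constant $c$ with the following property. For every Boolean formula of depth $K\ge2$ with binary connectives, there is a template $\tau$ of size at most $2^{K^c}$ such that $\tau(a)\in L$ exactly when $a$ satisfies the formula. Every problem in $\mathrm{NC}^1$ reduces to a hard language by quasipolynomial projections.

### 2.3. Membership and Separation

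The *membership problem* for a class $\mathcal C$ asks whether the language of a given tree automaton belongs to $\mathcal C$. A sentence *separates* $L_1$ from $L_0$ if it holds on all trees of $L_1$ and on no tree of $L_0$.

## 3. History

**Logics.** Thomas [25] introduced chain logic and raised the membership problem for FO on trees. Aperiodicity, which characterizes FO on words, is not sufficient on trees [15, 21]. Algorithms are known when the ancestor order is replaced by the child relation [3], and for low levels of the alternation hierarchy [8].

Noneffective characterizations were given by Ésik and Weil [12] for logics with Lindström quantifiers, and by Bojańczyk, Straubing and Walukiewicz [9] for FO, CTL\*, PDL and chain logic. Tame congruence theory was proposed as a route to algorithms in [7, 5]. The problem for FO is described as open in [4].

**Circuits.** Boolean formula evaluation is $\mathrm{NC}^1$-complete [10], and all visibly pushdown languages lie in $\mathrm{NC}^1$ [11]. Lohrey [17] studied which regular tree languages have smaller parallel complexity. Göller and Grosshans [13] classified visibly pushdown languages with respect to $\mathrm{AC}^0$, up to an intermediate family.

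**Undecidability.** Negative answers were known for certain pseudovarieties of semigroups [1], for positive FO on words [16], and for the type set of a finitely generated variety [18]. We use none of them. The idea behind Lemma 4.1, that a suitable gate makes two trees harder to distinguish, comes from the proofs that Boolean formula evaluation is undefinable [21, 6, 9].

## 4. Tools

We need a logical tool for proving undefinability, and a convenient encoding of Turing machines.

### 4.1. Gates and Amplification

Fix a threshold $T\ge2$. Lists are encoded as right combs. A *gate* is a tree consisting of a special unary root above a list of *clauses*. A clause is a list of signed trees $+s$ or $-s$, called *inputs*.

Suppose a bit is attached to each input. A clause is true if its positive inputs have bit 1 and its negative inputs have bit 0. The *value* of the gate is 1 if at least $T$ clauses are true, and 0 otherwise. This value is FO-definable from the bits of the inputs. Every Boolean function of $w$ variables is computed by a gate with at most $T2^w$ clauses of $w$ inputs each.

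A *graded congruence* is a sequence $\equiv_0\ \supseteq\ \equiv_1\ \supseteq\cdots$ of congruences on trees such that $\equiv_0$ relates all trees. It is *amplifying* if there are two gates $G_0(s_0,s_1)$ and $G_1(s_0,s_1)$ of fixed shapes, whose inputs are copies of $s_0$ and $s_1$, such that:

- $G_b(s_0,s_1)$ has value $b$ when $s_0$ has bit 0 and $s_1$ has bit 1;
- $s_0\equiv_k s_1$ implies $G_0(s_0,s_1)\equiv_{k+1}G_1(s_0,s_1)$.

A *substitution* replaces each symbol of arity $n$ by a fixed tree with $n$ holes, each occurring once.

**Lemma 4.1 (Amplification).** *Let $\mathcal Q$ have index at most $T-1$ and let $\varphi$ be a sentence of $\mathrm{CL}[\mathcal Q]$. There is a graded congruence $\equiv$ such that:*

1. *for some $k$, any two $\equiv_k$-equivalent trees agree on $\varphi$;*
2. *for every substitution $\sigma$, the relations $\sigma(t)\equiv_k\sigma(t')$ form an amplifying graded congruence.*

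*Proof.* Let $\Phi_k$ be the set of subformulas of $\varphi$ of quantifier rank at most $k$. Write $t\equiv_kt'$ if $C[t]$ and $C[t']$ agree on all of $\Phi_k$, for every context $C$ and every valuation by nodes and chains of $C$ that avoids the hole. This is a graded congruence satisfying (1).

For each subformula $\exists X\theta$ with $X$ a chain variable, let $\theta^+(u,X')$ state that $\theta(Z\cup X')$ holds for some set $Z$ of proper ancestors of $u$. The subformulas of $\varphi$ and the formulas $\theta^+$ define finitely many regular languages of trees with valuations. Hence there is $n\ge1$ such that none of them distinguishes $Y^n$ from $Y^{2n}$, for any context $Y$ in which no variable is interpreted.

Let $N=T-1$, and let $P$ be a common period of the node quantifiers in $\varphi$. Put $u_0=0^n$ and $u_1=10^{n-1}$. Each clause of $G_0$ and $G_1$ has a single positive input. These inputs are $s_0$ or $s_1$ according to the bit strings
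$$u_0\,u_1^{N}u_0^{N+P}\,u_0\quad\text{for }G_0,\qquad u_0\,u_1^{N+P}u_0^{N}\,u_0\quad\text{for }G_1 .$$
The values are 0 and 1, as required.

Assume $\sigma(s_0)\equiv_k\sigma(s_1)$. Fix a context with a valuation, and absorb into it the image of the root of the gate. The two trees to be compared have the form
$$C\,Y_0\,Y_{c_1}\cdots Y_{c_m}\,Y_0[e],\qquad m=2N+P .$$
Here $Y_0$ is an $n$-th power, and $Y_1$ is obtained from it by replacing its first input $\sigma(s_0)$ with $\sigma(s_1)$. We call the $Y_{c_j}$ the *middle factors*. We use the following observation.

> Consider a formula $\theta\in\Phi_k$, or the corresponding $\theta^+$, whose additional variables are interpreted in a middle factor $Y_{c_j}$. Its truth value is the same as in $CY_0Y_{c_j}Y_0[e]$.

Indeed, the inputs of the other factors contain no interpreted variable and no ancestor of a node of $Y_{c_j}$. So we may replace all other factors by $Y_0$, and then remove the surplus copies by the choice of $n$.

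It suffices to compare the two trees on formulas of $\Phi_{k+1}$ that begin with a quantifier.

*Case 1: the formula is $Hx.(\theta_a)_a$.* This includes $\exists x$. A node outside the middle factors is selected and labeled identically in both trees, as we see by replacing every $Y_1$ with $Y_0$. By the observation, each middle factor $Y_c$ contributes a forest context $X_c$ that depends only on $c$. The two selected forests are therefore of the form $C'X_1^NX_0^{N+P}[f]$ and $C'X_1^{N+P}X_0^N[f]$. Each belongs to $H$ exactly when $C'X_1^NX_0^N[f]$ does.

*Case 2: the formula is $\exists X\theta$.* Take a witnessing chain in one tree. If it avoids the first inputs of all middle factors, it is also a witness in the other tree. Otherwise it meets exactly one of them, with root $u$, in a set $X'$. Its remaining nodes are proper ancestors of $u$, so $\theta^+(u,X')$ holds. Since $N\ge1$, the other tree has a middle factor of the same kind. The observation gives a witnessing chain there. ∎

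### 4.2. Rewriting Systems

Let $\Gamma$ be a finite alphabet, $c\in\Gamma$ a letter, and $d\notin\Gamma$ an end marker. Put $e_r=c^{r-1}d$ for $r\ge1$.

A *system* consists of two regular sets $\mathit{Grow},\mathit{Exit}\subseteq\Gamma^*d$ and a length-preserving relation $\to$ on $\Gamma^*d$, recognized by an automaton reading pairs of letters. The system is:

- *blocked at $B$* if no $e_r$ reaches $\mathit{Exit}$ by $\to^*$, and $e_B$ does not reach $\mathit{Grow}$;
- *open at $B$* if $e_r$ reaches $\mathit{Grow}$ for all $r<B$, and $e_B$ reaches $\mathit{Exit}$.

**Lemma 4.2.** *From a deterministic Turing machine $M$ one can compute a system that is blocked at some $B$ if $M$ rejects the empty input, and open at some $B$ if $M$ accepts it.*

*Proof.* Assume the tape is infinite to the right only. Words of length $r$ encode configurations on $r-1$ cells, and $c$ is a fresh letter. For $r\ge2$, the word $e_r$ rewrites to the initial configuration. A configuration rewrites to its successor whenever the head stays within its cells.

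The set $\mathit{Grow}$ consists of $d$ and the configurations whose head is about to leave on the right. The set $\mathit{Exit}$ consists of the accepting configurations. If $M$ halts after visiting $s$ cells, take $B=s+1$. ∎

## 5. Checksum Trees

In this section, we associate two disjoint regular languages $L_0,L_1$ to a system and a threshold $T$.

### 5.1. Checksums

Let $\mathbb G=(\mathbb Z/3\mathbb Z)^{\Gamma\cup\{d\}}$, and identify letters with basis vectors. For $p\in\{0,1\}^r$ and a word $x$ of length $r$, the *checksum* is $\langle p,x\rangle=\sum_l p_lx_l\in\mathbb G$.

**Fact 5.1.** *Let $a,a'$ be letters and $F,R\in\mathbb G$, with $(a',R)\ne(a,F)$. If $b\in\{0,1\}$ and $F+ba\in\{R,R+a'\}$, then $b=[F\notin\{R,R+a'\}]$.*

*Proof.* The pairs $\{F,F+a\}$ and $\{R,R+a'\}$ are distinct, since equality would force $(a',R)=(a,F)$ or $a+a'=0$. So they share at most one element. ∎

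### 5.2. The Languages

A *block* is a leaf 0, a leaf 1, or a *row*. A row is a list of $n\ge1$ *cells* whose labels spell a word $x\in\Gamma^*d$. The first children of the $i$-th cell are gates $w_{i,h,h'}$, one for each $h,h'\in\mathbb G$, called its *witnesses*. If $i<n$, its only other child is the next cell.

The remaining children of the last cell depend on the kind of the row, which is recorded in the labels.

- In a *plain* row, the labels also spell a word $y$ with $x\to y$. There is one remaining child, a block $t'$ called the *successor*.
- In an *exiting* row, $x\in\mathit{Exit}$. There is one remaining child, a gate $w$.
- In a *growing* row, $x\in\mathit{Grow}$. There are two remaining children, gates $w$ and $w'$, in this order.

The inputs of all these gates are blocks.

We define a relation $t\models(z,g)$, for $z\in\mathbb G$ and $g\in\{0,1\}$, by induction. Intuitively, $z$ is the checksum of the stack and $g$ is the value of $t$.

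The leaf $g$ satisfies $(z,g)$ for every $z$. A gate satisfies $(z,g)$ if its inputs $s_m$ satisfy $(z,b_m)$, for bits $b_m$ that give the gate the value $g$. A row satisfies $(z,g)$ if there is $q\in\{0,1\}^n$ such that $z=\langle q,x\rangle$ and the following conditions hold, where $R_i=\sum_{l>i}q_lx_l$.

- **(V1)** $w_{i,h,h'}\models\big(\langle q_1\cdots q_{i-1}[R_{i-1}=h],\,e_i\rangle,\ [R_i=h']\big)$ for all $i,h,h'$.
- **(V2)** If the row is plain, $t'\models(\langle q,y\rangle,g)$.
- **(V3)** If it is exiting or growing, $w\models(\langle q,e_n\rangle,g)$.
- **(V4)** If it is growing, $w'\models(\langle q_1\cdots q_ng,\,e_{n+1}\rangle,g)$.

For $b\in\{0,1\}$, let $L_b$ be the set of gates satisfying $(bd,b)$. A straightforward induction shows that a tree determines its value $g$. Hence $L_0\cap L_1=\emptyset$.

Both languages are recognized by a nondeterministic top-down automaton $\mathcal A$, with one initial state for each. Along a row, it guesses the bits $q_i$. It stores $g$, the remainder $R_i$, the partial sums of $\sum q_ly_l$ and $\sum q_lc$, and a state of a word automaton for $\to$, $\mathit{Grow}$ or $\mathit{Exit}$. In a gate, it stores $z$ and the announced value, guesses the bits of the inputs, and counts true clauses up to $T$.

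We record one property of these runs.

> (★) In a fixed row, the transitions used are functions of $q$ and $g$. In a fixed gate, they are functions of $z$ and the bits of the inputs.

### 5.3. Assembling Blocks

The next lemma is all that we need from open systems. When $r$ is fixed, we write $j^+=\min(j+1,r+1)$.

**Lemma 5.2.** *Assume the system is open at $B$, and let $1\le r\le B$. There is a tree with holes $\Lambda_r$, each hole having a type $(j,\alpha,\beta)$ where $1\le j\le\min(r+1,B)$ and $\alpha,\beta$ are Boolean functions, with the following property. Let $p\in\{0,1\}^{r+1}$. Fill each hole with a gate satisfying*
$$\big(\langle p_1\cdots p_{j-1}\,\alpha(p_j,\dots,p_{r+1}),\ e_j\rangle,\ \ \beta(p_{j^+},\dots,p_{r+1})\big).$$
*Then the resulting block satisfies $(\langle p_1\cdots p_r,e_r\rangle,\ p_{r+1})$.*

*Proof.* Take a derivation from $e_r$ to $\mathit{Grow}$ if $r<B$, and to $\mathit{Exit}$ if $r=B$. Let $\Lambda_r$ consist of one plain row per step, followed by a growing or exiting row, with holes in place of all gates. Use $q=p_1\cdots p_r$ in every row.

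The witnesses of a $j$-th cell have a type with first component $j$, by (V1). The gate $w$ has $j=r$, $\alpha=p_r$ and $\beta=p_{r+1}$. The gate $w'$ has $j=r+1$ and $\alpha=\beta=p_{r+1}$. ∎

## 6. Main Results: From Separation to Membership

A sentence separating $L_1$ from $L_0$ cannot check that a tree belongs to one of them. We remedy this by writing the run of $\mathcal A$ into the tree, in a code that only a separator can read.

A *certificate* of a bit $b$ is either the leaf $b$, or a tree built as follows. Take a tree of $L_b$, called the *skeleton*, with an accepting run of $\mathcal A$. Give each inner node one *extra child* for each transition $\delta$ of $\mathcal A$, replacing its label by a copy of larger arity. This child is a gate whose inputs are certificates. Its value, computed from the bits they certify, must be 1 exactly when the run uses $\delta$ at that node.

Since $L_0\cap L_1=\emptyset$, no tree certifies both bits. Let $\mathit{Cert}$ be the set of certificates of 1. It is effectively regular, since an automaton can guess all runs and bits and check them.

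**Theorem 6.1.**

1. *If the system is blocked, $\mathit{Cert}$ is definable in FO.*
2. *If the system is open, $\mathit{Cert}$ is hard, and it is not definable in $\mathrm{CL}[\mathcal Q]$ for any $\mathcal Q$ of index at most $T-1$.*

No decidable set contains all machines that reject the empty input and none that accepts it. With Lemma 4.2, this gives our two main theorems. For the first one, choose $T\ge2$ larger than the index of $\mathcal Q$.

**Theorem 6.2.** *Let $\mathcal Q$ be a family of bounded index. Every class $\mathcal C$ with $\mathrm{FO}\subseteq\mathcal C\subseteq\mathrm{CL}[\mathcal Q]$ has undecidable membership.*

**Theorem 6.3.** *Every class that contains FO and contains no hard language has undecidable membership.*

Some hypothesis on $\mathcal Q$ is needed, since allowing all regular quantifiers yields all regular languages.

**Corollary 6.4.** *Membership is undecidable for chain logic, for FO with modulo counting, for $\mathrm{AC}^0$, and for $\mathrm{AC}^0[p]$ with $p$ prime. Moreover, it is undecidable whether a visibly pushdown language belongs to $\mathrm{TC}^0$, unless every problem in $\mathrm{NC}^1$ has constant-depth threshold circuits of quasipolynomial size.*

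*Proof.* The two logics fall under Theorem 6.2. For distinct primes $p,p'$, counting modulo $p'$ is in $\mathrm{NC}^1$, but requires size $2^{n^{\Omega(1)}}$ for constant-depth circuits with AND, OR, NOT and modulo $p$ gates [23]. So $\mathrm{AC}^0$ and $\mathrm{AC}^0[p]$ contain no hard language.

The linearization of an FO language is in $\mathrm{TC}^0$, because the tree can be recovered by counting brackets. A template gives a projection to linearizations as well. So Theorem 6.3 yields the last claim. ∎

The last claim has to be conditional: if $\mathrm{TC}^0=\mathrm{NC}^1$, the problem is trivial.

We now turn to the proof of Theorem 6.1. Item (2) is proved in Section 8. Item (1) follows from the next proposition, which is proved in Section 7.

**Proposition 6.5.** *If the system is blocked, some FO sentence $\psi$ separates $L_1$ from $L_0$.*

*Proof of Theorem 6.1(1).* FO can check that a tree has the shape of a certificate, that is, that it alternates between skeletons and extra gates as prescribed.

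Call a node a *start* if it is the root or an input of an extra gate. Its *presumed bit* is its label if it is a leaf. Otherwise, it is the truth value of $\psi$ relativized to the skeleton rooted there. Presumed bits are FO-definable, and so are the resulting presumed values of the extra gates. Consider the sentence stating that:

- the tree has the right shape;
- at each inner node of a skeleton, exactly one extra gate has presumed value 1;
- in each skeleton, the corresponding transitions form an accepting run of $\mathcal A$;
- the root has presumed bit 1.

In a certificate, the presumed bits are the certified ones. So every tree of $\mathit{Cert}$ satisfies this sentence.

Conversely, suppose the sentence holds. Every skeleton has an accepting run, so it lies in $L_0\cup L_1$. Hence it lies in $L_b$, where $b$ is its presumed bit. By induction from the leaves, every start carries a certificate of its presumed bit. ∎

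## 7. Blocked Systems: Proof of Proposition 6.5

We first give a recursive procedure that computes $b$ from a tree of $L_b$. We then describe its execution in FO.

### 7.1. An Evaluation Procedure

The procedure $\mathrm{Eval}(u,x,p)$ takes a block or gate $u$, a word $x\in\Gamma^*d$ of length $r$, and a *stack* $p\in\{0,1\}^r$. It either returns a bit or raises an *alarm* $(i,b)$ of *index* $i\le r$. An alarm aborts all pending calls until it is caught. Children are visited from left to right.

On a leaf, return its label. On a gate, call $\mathrm{Eval}(s,x,p)$ on every input $s$, and return the resulting value of the gate.

On a row spelling $\tilde x$, process the cells $i=1,\dots,r$ as follows.

1. Let $F=\sum_{l>i}p_lx_l$.
2. For each $h'$, call $\mathrm{Eval}(w_{i,F+x_i,h'},\,e_i,\,p_1\cdots p_i)$. Let $R$ be the element $h'$ for which 1 is returned.
3. *Test* the cell. If $(\tilde x_i,R)\ne(x_i,F)$, raise $\big(i,[F\notin\{R,R+\tilde x_i\}]\big)$.

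If all tests pass, continue according to the kind of the row.

- Plain: return $\mathrm{Eval}(t',y,p)$.
- Exiting: return $\mathrm{Eval}(w,e_r,p)$.
- Growing: let $g=\mathrm{Eval}(w,e_r,p)$, and call $\mathrm{Eval}(w',e_{r+1},p_1\cdots p_rg)$. If this last call returns $b$, return $b$. If it raises $(r+1,b)$, catch the alarm and return $b$.

**Lemma 7.1.** *Assume $u\models(\langle p,x\rangle,g)$. Then $\mathrm{Eval}(u,x,p)$ is well defined, and it either returns $g$ or raises $(i,p_i)$ for some $i$. If $u$ is a row and all its tests pass, then $\tilde x=x$.*

*Proof.* We use induction on $u$. Leaves and gates are immediate.

For a row, let $q$ and $R_i$ be as in the definition of $\models$, and put $F_i=\sum_{l>i}p_lx_l$. We show that the following invariant holds whenever step $i$ is reached:
$$R_{i-1}=F_{i-1},\qquad \tilde x_l=x_l\ \text{ and }\ q_l=p_l\ \text{ for all }l<i.$$
It holds for $i=1$, because both sides equal the checksum. If it holds at $i\le r$, then the first $i-1$ letters of $\tilde x$ differ from $d$, so the $i$-th cell exists.

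Since $R_{i-1}=F_i+p_ix_i$, we have $[R_{i-1}=F_i+x_i]=p_i$. By (V1), the witnesses that are called satisfy $(\langle p_1\cdots p_i,e_i\rangle,[R_i=h'])$. By induction, either one of them raises a correct alarm, or we obtain $R=R_i$.

Now $F_i+p_ix_i=R_i+q_i\tilde x_i$. If the test raises an alarm, its bit is $p_i$ by Fact 5.1. Otherwise $\tilde x_i=x_i$ and $R_i=F_i$, so $q_i=p_i$, and the invariant is preserved.

If all tests pass, then $\tilde x_r=d$. Hence $\tilde x=x$ and $q=p$. The remaining calls satisfy the induction hypothesis by (V2)–(V4). In the growing case, an alarm of index $r+1$ carries the bit $g$. ∎

For $t\in L_b$, the call $\mathrm{Eval}(t,d,b)$ therefore returns $b$ or raises $(1,b)$. We call it *the execution* on $t$. No test uses the first bit of the stack, so the execution does not depend on knowing $b$.

Assume now that the system is blocked at $B$. The word argument of each call is reachable from some $e_r$. By Lemma 7.1, the execution never passes all tests of an exiting row, nor of a growing row of length $B$. Hence all stacks have length at most $B$.

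### 7.2. Describing the Execution in FO

The recursion depth is unbounded. However, the test of a $j$-th cell uses only stack bits of index greater than $j$. This permits a definition by downward induction on $j$.

Attach a word $x(u)$ to every block or gate $u$, as follows.

- The root gets $d$, and the witnesses of an $i$-th cell get $e_i$.
- The successor of a plain row gets the word $y$ of that row.
- The gates $w$ and $w'$ of a row with $n$ cells get $e_n$ and $e_{n+1}$.
- The inputs of a gate get the word of that gate.

Whenever the execution calls $u$, its word argument is $x(u)$. The *height* of $u$ is $|x(u)|$. For each fixed word $x$, the property $x(u)=x$ is FO-definable.

A *push gate* is the root or the gate $w'$ of a growing row. In the latter case, its *companion* is the gate $w$ of that row. Let $o_l(u)$ be the lowest push gate of height $l$ on the branch from the root to $u$.

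Along pending calls, the height increases only at push gates, and then by one. So the $l$-th bit of the stack at $u$ was introduced at $o_l(u)$. An alarm of index $l$ leaving $u$ aborts exactly the calls up to and including $o_l(u)$.

For cells $\kappa,\kappa'$, write $\kappa\prec\kappa'$ if the first non-witness child of $\kappa$ precedes that of $\kappa'$ in prefix order. Tests are performed in this order.

For $j=B,B-1,\dots,1$, we make three definitions in turn. A value that refers to a nonexistent node or element is taken to be 0.

**(a) Estimates.** Let $u$ be a block of height $j$. Follow successors from $u$ until a leaf or a non-plain row is reached. For a leaf, $\mathrm{est}(u)$ is its label. For a growing row whose push gate $v$ has height $j+1\le B$, it is $\mathrm{res}(v)$, defined in (c) at the previous stage. In all other cases it is 0. For a gate of height $j$, $\mathrm{est}$ is its value on the estimates of its inputs.

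**(b) Tests.** Let $\kappa$ be the $j$-th cell of a row $u$ of height $r$, where $j\le r\le B$. Put $x=x(u)$ and
$$F(\kappa)=\sum_{j<l\le r}\mathrm{est}\big(\text{companion of }o_l(u)\big)\cdot x_l .$$
These companions have height at least $j$, so their estimates are already defined. The witnesses $w_{j,F(\kappa)+x_j,h'}$ are called *selected*. Let $R(\kappa)$ be the first $h'$ whose selected witness has estimate 1. We say that $\kappa$ *fails* if step 3 of the procedure raises an alarm on the values $F(\kappa),R(\kappa)$. In that case, $\mathrm{bit}(\kappa)$ is the bit of this alarm.

**(c) First alarms.** Let $v$ be a push gate of height $j$. A $j$-th cell $\kappa$ below $v$ is *exposed in $v$* if the path from $v$ to $\kappa$ satisfies two conditions:

- (i) all blocks and gates on it have height between $j$ and $B$, and all witnesses on it are selected;
- (ii) it contains no push gate $v'$ of height greater than $j$ such that $\mathrm{first}(v')$ is defined and $\mathrm{first}(v')\prec\kappa$.

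Let $\mathrm{first}(v)$ be the $\prec$-least failing cell exposed in $v$, if there is one. Put $\mathrm{res}(v)=\mathrm{bit}(\mathrm{first}(v))$ in that case, and $\mathrm{res}(v)=\mathrm{est}(v)$ otherwise.

Each of these finitely many notions is FO-definable from earlier ones. It remains to check that they describe the execution.

**Lemma 7.2.** *The following hold during the execution on a tree of $L_0\cup L_1$.*

1. *If a call on $u$ returns, it returns $\mathrm{est}(u)$.*
2. *When a cell $\kappa$ is processed, $F=F(\kappa)$. If its test is reached, then $R=R(\kappa)$.*
3. *Let $v$ be a push gate of height $j$. If the call on $v$ returns, $\mathrm{first}(v)$ is undefined. If it ends with an alarm of index $j$ raised at $\kappa$, then $\mathrm{first}(v)=\kappa$.*

*Proof.* We use induction on time. Item (1) is immediate for leaves, gates and plain rows. For growing rows, it follows from (1)–(3) applied to the call on the push gate. Calls on exiting rows never return.

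For (2), the stack bit $p_l$ with $l\ge2$ is the value returned by the companion of $o_l(u)$. So (1) gives $F=F(\kappa)$. The witnesses that are called are then the selected ones, and (1) gives $R=R(\kappa)$.

For (3), we use the following claim.

> *Claim.* Suppose the call on a push gate $v$ is pending when a cell $\kappa_0$ is tested. Then no cell $\kappa\prec\kappa_0$ exposed in $v$ fails. If the call on $v$ returns, then no cell exposed in $v$ fails.

Let $j$ be the height of $v$, and let $\kappa$ be such an exposed cell. By (i), every push gate that is called strictly below $v$ on the path to $\kappa$ has height greater than $j$.

We first show that $\kappa$ has been tested. The path to $\kappa$ enters only selected witnesses. So the execution can miss $\kappa$ only if an alarm, raised at some $\kappa'\prec\kappa$, aborts a call on this path. This alarm did not abort the call on $v$. Hence it was caught on leaving a push gate $v'$ that lies on the path strictly below $v$. By induction, $\mathrm{first}(v')=\kappa'$, which contradicts (ii).

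So $\kappa$ has been tested. An alarm raised there would have index $j$ and would abort the call on $v$. Therefore the test passed, and $\kappa$ does not fail, by (2). This proves the claim.

The first half of (3) follows at once. For the second half, $\kappa$ fails by (2), and no earlier exposed cell fails by the claim. It remains to see that $\kappa$ is exposed in $v$.

All calls on the path to $\kappa$ are pending when $\kappa$ is tested. Their heights are at least $j$, since otherwise a lower push gate of height $j$ would stop the alarm. Together with (2), this gives (i). Condition (ii) is the claim applied to the push gates on the path, with $\kappa_0=\kappa$. ∎

By Lemmas 7.1 and 7.2, the root of every tree in $L_b$ satisfies $\mathrm{res}=b$. This proves Proposition 6.5.

## 8. Open Systems: Proof of Theorem 6.1(2)

Assume the system is open at $B$. Both parts of the proof fill the holes of the trees $\Lambda_r$ recursively, and they terminate for the same reason.

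A *profile* is a sequence of integers $k_1>\dots>k_{r+1}\ge0$ with $1\le r\le B$. A profile is *smaller* than another if it is smaller at the first position where they differ, or if it properly extends the other. This is a strict linear order. There are at most $(K+2)^{B+1}$ profiles with entries at most $K$.

The following fact is immediate.

**Fact 8.1.** *Let $(k_1,\dots,k_{r+1})$ be a profile, $1\le j\le\min(r+1,B)$ and $0\le k<k_{j^+}$. Then $(k_1,\dots,k_j,k)$ is a smaller profile.*

### 8.1. Undefinability

**Lemma 8.2.** *Let $\equiv$ be an amplifying graded congruence. For every $K\ge1$, there are $t_0\in L_0$ and $t_1\in L_1$ with $t_0\equiv_Kt_1$.*

*Proof.* Say that a family $(t_p)$, indexed by $p\in\{0,1\}^{r+1}$, *realizes* $(k_1,\dots,k_{r+1})$ if:

- $t_p\models(\langle p_1\cdots p_r,e_r\rangle,p_{r+1})$ for all $p$;
- $t_p\equiv_{k_i}t_{p'}$ whenever $p$ and $p'$ differ only in coordinate $i$.

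Suppose a family of blocks realizes $(k_1,\dots,k_{r+1})$. Then the gates
$$u_{p_1\cdots p_rg}=G_g(t_{p_1\cdots p_r0},\,t_{p_1\cdots p_r1})$$
realize $(k_1,\dots,k_r,k_{r+1}+1)$. This follows from amplification for the last coordinate, and from congruence for the others.

We show that every profile with entries at most $K$ is realized by blocks, by induction on the profile. If $k_{r+1}=0$, let $t_p$ be the leaf $p_{r+1}$.

Otherwise, consider a hole of $\Lambda_r$ of type $(j,\alpha,\beta)$. By Fact 8.1 and induction, blocks realize $(k_1,\dots,k_j,k_{j^+}-1)$. So gates realize $(k_1,\dots,k_j,k_{j^+})$. To build $t_p$, fill the hole with the gate of index
$$\big(p_1,\dots,p_{j-1},\ \alpha(p_j,\dots,p_{r+1}),\ \beta(p_{j^+},\dots,p_{r+1})\big).$$
Lemma 5.2 gives the first requirement.

For the second, change the bit $p_i$. If $i<j$, only coordinate $i$ of the index changes. If $i\ge j$, coordinate $j$ may change, and $k_j\ge k_i$. The last coordinate may change only if $i\ge j^+$, and then $k_{j^+}\ge k_i$. In all cases, the content of the hole stays in its $\equiv_{k_i}$-class, and hence so does $t_p$.

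Finally, the profile $(K,K-1)$ yields gates realizing $(K,K)$. Take $t_0=u_{00}$ and $t_1=u_{11}$. ∎

Let $\varphi$ be a sentence of $\mathrm{CL}[\mathcal Q]$, where $\mathcal Q$ has index at most $T-1$. Let $\equiv$ be given by Lemma 4.1. We show by induction on $K$ that there are certificates $c_0\equiv_Kc_1$ of 0 and 1. It then follows that $\varphi$ does not define $\mathit{Cert}$.

For $K=0$, take the two leaves. For $K\ge1$, amplify the certificates obtained for $K-1$. This gives gates $a_0\equiv_Ka_1$ of values 0 and 1, whose inputs are certificates.

Let $\sigma$ be the substitution that gives each inner node of a skeleton all its extra children, each equal to $a_0$. Lemmas 4.1 and 8.2 give $t_b\in L_b$ with $\sigma(t_0)\equiv_K\sigma(t_1)$. Choose an accepting run on each $t_b$. In $\sigma(t_b)$, replace $a_0$ by $a_1$ at the extra children that name the transitions used. This preserves $\equiv_K$ and yields a certificate of $b$, which completes the induction.

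### 8.2. Hardness

Fix a Boolean formula of depth $K\ge2$, and put $m=(K+2)^{B+1}$. We view its subformulas as functions of the assignment. A subformula is *lower* than another if it has smaller depth.

For each subformula $v$, we build a template $\tau_v$ such that $\tau_v(a)$ is a certificate of $v(a)$ for every assignment $a$. If $v$ is a variable, $\tau_v$ is a leaf. Otherwise, we first build the skeleton and then add the extra children.

**The skeleton.** We define a template $\mathrm{Block}(v_1,\dots,v_{r+1};f_1,\dots,f_r;S)$ whenever:

- $S$ is a set of subformulas containing $v_1,\dots,v_{r+1}$, and the depths of $v_1,\dots,v_{r+1}$ form a profile;
- each $f_i$ is a Boolean function of $v_i$ and of the members of $S$ lower than $v_i$.

Under every assignment, this template will satisfy $(\langle f_1\cdots f_r,e_r\rangle,v_{r+1})$.

If $v_{r+1}$ is a variable, take the leaf carrying it. Otherwise, take $\Lambda_r$ and put $p=(f_1,\dots,f_r,v_{r+1})$.

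Consider a hole of type $(j,\alpha,\beta)$. Let $f'_j=\alpha(p_j,\dots,p_{r+1})$, which is a function of $v_j$ and of lower members of $S$. Let $S'$ be $S$ together with the two immediate subformulas of $v_{j^+}$. Then $\beta(p_{j^+},\dots,p_{r+1})$ is a function of the members $u$ of $S'$ that are lower than $v_{j^+}$. Fill the hole with a gate computing this function, in which the input for $u$ is
$$\mathrm{Block}(v_1,\dots,v_j,u;\ f_1,\dots,f_{j-1},f'_j;\ S').$$
The profile decreases by Fact 8.1, and the construction is correct by Lemma 5.2.

The skeleton for $v$ is a gate computing $v$ from its immediate subformulas. The input for $u$ is $\mathrm{Block}(v,u;v;S_0)$, where $S_0$ consists of $v$ and its immediate subformulas. Under the assignment $a$, this gate belongs to $L_{v(a)}$.

The recursion has depth at most $m$, so all sets $S$ have size $O(m)$. Each gate therefore has $2^{O(m)}$ inputs. The trees $\Lambda_r$ are fixed. Hence the skeleton has size $2^{O(m^2)}$.

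**The extra children.** By (★), the transition used at a node of the skeleton is a function of the members of the current set $S$ or $S'$. All of them except $v$ are lower than $v$, and $v$ is a function of the others.

So each statement "the run uses $\delta$ here" is a function of $O(m)$ subformulas $u$ lower than $v$. Compute it by a gate whose inputs are the templates $\tau_u$. This completes the definition of $\tau_v$.

Each level of the formula multiplies the size by $2^{O(m^2)}$. The template for the whole formula thus has size $2^{O(Km^2)}$. This is at most $2^{K^c}$ for a constant $c$ depending only on the system and on $T$. Hence $\mathit{Cert}$ is hard, and Theorem 6.1 is proved. ∎

**Remark 8.3 (A fixed alphabet).** All results hold for binary trees with inner labels $a,b$ and leaves $0,1$. Keep the leaves 0 and 1. Encode the $i$-th remaining symbol by an $a$-node whose left child is a $b$-comb of length $i$, and whose right child is a $b$-comb listing the children.

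This is an injective substitution. It maps FO languages to FO languages, and templates to templates of linear size. The proof in Section 8.1 applies unchanged, since Lemma 4.1 allows arbitrary substitutions.

On finite binary trees with left and right tests, CTL\* has the same expressive power as FO [14], and PDL lies between CTL\* and chain logic (see [9]). So Theorem 6.2 applies to both.

## 9. Conclusion

On finite trees, membership remains undecidable when FO is enriched with chain quantifiers, modulo counting or finitely many regular quantifiers. It is also undecidable for $\mathrm{AC}^0$ and $\mathrm{AC}^0[p]$. For a logic with an effective syntax, the definable languages are recursively enumerable. Our results imply that the undefinable ones are not, which rules out any effective characterization by forbidden patterns.

Two questions remain. Our projections have quasipolynomial size, and we do not know whether Theorem 6.3 holds with polynomial ones. Also, our method does not apply to classes that fail to contain FO. In particular, it leaves open the other half of the conjecture in [7], which concerns Boolean combinations of deterministic top-down languages.

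## References

1. D. Albert, R. Baldinger, J. Rhodes. Undecidability of the identity problem for finite semigroups. *J. Symbolic Logic* 57, 1992.
2. D. A. M. Barrington, K. Compton, H. Straubing, D. Thérien. Regular languages in NC¹. *J. Comput. System Sci.* 44, 1992.
3. M. Benedikt, L. Segoufin. Regular tree languages definable in FO and in FOmod. *ACM Trans. Comput. Logic* 11, 2009.
4. M. Benerecetti, D. Della Monica, A. Matteo, F. Mogavero, G. Puppis. Automaton-based characterisations of first order logic over infinite trees. arXiv:2604.26364, 2026.
5. A. Blumensath. Some remarks on first-order definable tree languages. arXiv:2407.01169, 2024.
6. M. Bojańczyk. *Decidable Properties of Tree Languages*. PhD thesis, University of Warsaw, 2004.
7. M. Bojańczyk, H. Michalewski. Some connections between universal algebra and logics for trees. arXiv:1703.04736, 2017.
8. M. Bojańczyk, L. Segoufin. Tree languages defined in first-order logic with one quantifier alternation. *Log. Methods Comput. Sci.* 6(4), 2010.
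9. M. Bojańczyk, H. Straubing, I. Walukiewicz. Wreath products of forest algebras, with applications to tree logics. *Log. Methods Comput. Sci.* 8(3), 2012.
10. S. Buss. The Boolean formula value problem is in ALOGTIME. *STOC*, 1987.
11. P. Dymond. Input-driven languages are in log n depth. *Inform. Process. Lett.* 26, 1988.
12. Z. Ésik, P. Weil. Algebraic characterization of logically defined tree languages. *Internat. J. Algebra Comput.* 20, 2010.
13. S. Göller, N. Grosshans. The AC⁰-complexity of visibly pushdown languages. *STACS*, 2024.
14. T. Hafer, W. Thomas. Computation tree logic CTL\* and path quantifiers in the monadic theory of the binary tree. *ICALP*, 1987.
15. U. Heuter. First-order properties of trees, star-free expressions, and aperiodicity. *RAIRO Theor. Inform. Appl.* 25, 1991.
16. D. Kuperberg. Positive first-order logic on words. *LICS*, 2021.
17. M. Lohrey. On the parallel complexity of tree automata. *RTA*, 2001.
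18. R. McKenzie, J. Wood. The type set of a variety is not computable. *Internat. J. Algebra Comput.* 11, 2001.
19. R. McNaughton, S. Papert. *Counter-Free Automata*. MIT Press, 1971.
20. T. Place, M. Zeitoun. Going higher in first-order quantifier alternation hierarchies on words. *J. ACM* 66(2), 2019.
21. A. Potthoff. First-order logic on finite trees. *TAPSOFT*, 1995.
22. M.-P. Schützenberger. On finite monoids having only trivial subgroups. *Information and Control* 8, 1965.
23. R. Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. *STOC*, 1987.
24. H. Straubing, D. Thérien, W. Thomas. Regular languages defined with generalized quantifiers. *Inform. and Comput.* 118, 1995.
25. W. Thomas. Logical aspects in the study of tree languages. *CAAP*, 1984.
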